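\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gnp}{\mathcal G(n,p)}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\sm}{\setminus}

\title{Monochromatic cycle partitions in random graphs at the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $p\ge C(r)(\log n/n)^{1/r}$, then with high probability every $r$-coloring of the edges of $\Gnp$ admits a partition of the vertex set into $O(r^2\log r)$ monochromatic cycles. This confirms the thresholds proposed by Kor\'andi, Mousset, Nenadov, \v Skori\'c and Sudakov for covers, and by Lang and Lo for partitions. The number of cycles is optimal as well: $\Omega(r^2\log r)$ cycles can be necessary whenever $p\ll n^{-1/(r+1)}$. Along the way we show that the worst-case number of monochromatic cycles needed to partition an $r$-colored complete graph is $\Theta(r\log r)$.
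\end{abstract}

\section{Introduction}

How many monochromatic cycles\footnote{A single vertex or edge is also regarded as a cycle.} does it take to partition the vertex set of an $r$-edge-colored graph? For complete graphs, Erd\H os, Gy\'arf\'as and Pyber \cite{EGP} proved that $O(r^2\log r)$ cycles suffice, and conjectured that $r$ do. Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi \cite{GRSS} lowered the bound to $100r\log r$ when the graph is large in terms of $r$. The conjecture was refuted by Pokrovskiy \cite{Pok}, and Li and Wang \cite{LW} recently found colorings that need $(1-o(1))r\log\log r$ cycles. Other host graphs have been studied too. S\'ark\"ozy \cite{Sar} obtained the bound $25(\alpha r)^2\log(\alpha r)$ for graphs of independence number $\alpha$, and graphs of large minimum degree are treated by Di Braccio and Patel \cite{DP}.

Here the host is the random graph $\Gnp$. Bal and DeBiasio \cite{BD} showed that for $p\ll(\log n/n)^{1/r}$, with high probability (w.h.p.) some $r$-coloring cannot be covered by a bounded number of monochromatic components. Kor\'andi, Mousset, Nenadov, \v Skori\'c and Sudakov \cite{KMNSS} proved that for $p>n^{-1/r+\eps}$ there is always a cover by $O(r^8\log r)$ monochromatic cycles, which may overlap. They asked for disjoint cycles, for the threshold, and for the best number of cycles. Lang and Lo \cite{LL} found a partition into $O(r^4\log r)$ cycles in the denser range $p\ge 2^9r^5n^{-1/(2r)}$. Both papers suggest that the threshold has order $(\log n/n)^{1/r}$. For covers by trees this was proved by Buci\'c, Kor\'andi and Sudakov \cite{BKS}, who also showed that $\Theta(r^2)$ trees are needed near the threshold. Our main result settles the problem for cycles.

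\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$, and for every $r\ge2$ there is $C=C(r)$, such that the following holds. If $p\ge C(\log n/n)^{1/r}$, then w.h.p.\ for every $r$-coloring of the edges of $G\sim\Gnp$, the vertex set of $G$ can be partitioned into at most $C_0r^2\log r$ monochromatic cycles.
\end{theorem}

By \cite{BD}, the bound on $p$ has the right order. So does the number of cycles.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that for every fixed $r\ge2$ and $p\ll n^{-1/(r+1)}$, w.h.p.\ $G\sim\Gnp$ has an $r$-coloring in which every partition into monochromatic cycles uses at least $cr^2\log r$ cycles.
\end{theorem}

Both theorems rest on a deterministic result, which improves the bound of S\'ark\"ozy.

\begin{theorem}\label{thm:alpha}
Let $r\ge2$ and $\alpha\ge1$. Every $r$-edge-colored graph with independence number at most $\alpha$ can be partitioned into $O(\alpha r\log(\alpha r))$ monochromatic cycles. Some such graphs require $\Omega(\alpha r\log r)$ cycles.
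\end{theorem}

For $\alpha=1$ this shows that the answer to the problem of Erd\H os, Gy\'arf\'as and Pyber has order $r\log r$, with no assumption on the number of vertices.

\paragraph{Structure of the paper}
Section~\ref{sec:main} reduces Theorem~\ref{thm:main} to two lemmas, and Section~\ref{sec:tools} contains our tools. The first lemma is proved in Section~\ref{sec:bulk}. Section~\ref{sec:alpha} gives the upper bound in Theorem~\ref{thm:alpha}, which we use in Section~\ref{sec:small} to prove the second lemma. The lower bounds are in Section~\ref{sec:lower}, and we close with some open questions.

\paragraph{Notation}
Logarithms are natural. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, while those in $O_r(\cdot)$ depend on $r$ alone. We write $e(X,Y)$ for the number of edges between disjoint sets, and $N(v)$ for the neighborhood of $v$. A \emph{partition} of a colored graph always means a partition of its vertices into monochromatic cycles. Before converting cycles of an auxiliary graph into real cycles, we split each two-vertex cycle into single vertices, which at most doubles their number. Rounding is ignored where it is harmless.

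\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The property in Theorem~\ref{thm:main} is preserved when edges are added. We therefore assume, until Section~\ref{sec:lower}, that $G\sim\Gnp$ with $p=(C\log n/n)^{1/r}$, where $C$ is chosen after all other constants. Put
\[ \eps=(1000r)^{-401},\qquad \gamma=\frac1{32r^3},\qquad \nu=\frac{\gamma}{200r}. \]
Before exposing $G$, fix a set $U$ of $\eps n$ vertices. For an $r$-set $T$, let $N^*(T)$ be the set of common neighbors of $T$ in $U$. Its size should be about
\[ \mu=|U|p^r=\eps C\log n. \]
We call a set $P$ \emph{thin} if $|N^*(T)\cap P|<\nu\mu$ for every $r$-set $T$.

As in \cite{KMNSS}, we treat $O(1/p)$ exceptional vertices separately from the rest. The exceptional vertices are covered first, with the help of $U$. The rest of the graph tolerates this as long as a certain thin set is left untouched.

\begin{lemma}\label{lem:bulk}
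There is $K=K(r)$ such that for large $C$, w.h.p.\ every $r$-coloring of $G$ has the following property. There are disjoint sets $Q$ and $P$, where $|Q|\le K/p$ and $P$ is thin, such that $G-Z$ has a partition into $O(r^2\log r)$ cycles whenever $Q\subseteq Z\subseteq(Q\cup U)\sm P$.
\end{lemma}

\begin{lemma}\label{lem:small}
Fix $K$. For large $C$, w.h.p.\ every $r$-coloring of $G$ has the following property. For all disjoint sets $Q$ and $P$, where $|Q|\le K/p$ and $P$ is thin, there is a set $Z$ with $Q\subseteq Z\subseteq(Q\cup U)\sm P$ such that $G[Z]$ has a partition into $O(r^2\log r)$ cycles.
\end{lemma}

Take $Q$ and $P$ from the first lemma and $Z$ from the second. The partitions of $G[Z]$ and $G-Z$ together prove Theorem~\ref{thm:main}.

\section{Tools and preliminaries}\label{sec:tools}

We use the theorems of Hall, Dirac, Ramsey and Vizing, and the following classical facts.
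\begin{itemize}[nosep]
\item (Tur\'an) A graph with $s\ge2a$ vertices and independence number at most $a$ has at least $s^2/(4a)$ edges.
\item (Erd\H os--Gallai) A graph of average degree $d\ge2$ has a cycle of length at least $d$.
\item (Chv\'atal--Erd\H os \cite{CE}) A $\kappa$-connected graph with at least three vertices and independence number at most $\kappa$ is Hamiltonian.
\item (Bondy--Simonovits \cite{BS}) For $\ell\ge2$, a graph with $s$ vertices and more than $100\ell s^{1+1/\ell}$ edges has a cycle of length $2\ell$.
\end{itemize}
Besides the usual Chernoff bounds, we need that a sum $X$ of independent random variables with values in $[0,D]$ satisfies
\begin{equation}\label{eq:tail}
\Pr[X\ge2\mathbb EX+x]\le e^{-x/D}.
\end{equation}
This is Markov's inequality for $e^{X/D}$.

\begin{theorem}[Haxell \cite{Hax95}]\label{thm:hax}
Let $\cE_j$, $j\in J$, be families of $L$-sets. Suppose that for each non-empty $J'\subseteq J$, no set of at most $(2L-1)(|J'|-1)$ vertices meets all members of $\bigcup_{j\in J'}\cE_j$. Then one can choose pairwise disjoint sets, one from each $\cE_j$.
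\end{theorem}

\subsection{An absorbing lemma}

Absorbers have been used for cycle partitions since \cite{EGP}; see also \cite{Hax97}. We need one whose size depends polynomially on the number of colors, in dense as well as sparse graphs. The next definition covers both cases.

\begin{definition}
Let $k\ge1000$, $0<\theta\le k^{-300}$ and $0<p\le1$. An edge-colored graph on $n\ge3$ vertices is \emph{$(p,k,\theta)$-uniform} if $\theta p^2n\ge\log n$ and:
\begin{enumerate}[label=(U\arabic*),nosep]
\item every set $S$ of at least $\theta n$ vertices spans at least $p|S|^2/k$ edges of one color;
\item if $\cL$ is a set of vertex pairs forming a graph of maximum degree at most $\Delta$, and $Y$ is disjoint from these pairs, then
\[ \sum_{vw\in\cL}|N(v)\cap N(w)\cap Y|\le2p^2|\cL||Y|+\theta p^2n(|\cL|+\Delta|Y|). \]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cycles}
In a $(p,k,\theta)$-uniform graph on $n$ vertices the following hold.
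\begin{enumerate}[label=(\alph*),nosep]
\item Let $\cL$ and $Y$ be as in (U2) with $\Delta=2$. If each pair in $\cL$ has a list of more than $2p^2|\cL|+3\theta p^2n$ of its common neighbors in $Y$, then the lists have distinct representatives.
\item Let $S$ be a set of size $s\ge\sqrt\theta n$. There are a color $i$, a splitting of $S$ into sets $X$ and $Y$, and a graph $\Gamma$ on $X$, such that the ends of each edge of $\Gamma$ have at least $p^2s/(16k^2)$ common neighbors of color $i$ in $Y$. For every $2\le\ell\le s/(10^5k^2)$, the graph $\Gamma$ has a cycle of length $2\ell$, and $S$ spans a monochromatic cycle of length $4\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the lists of some $\cL'\subseteq\cL$ had a union of size less than $|\cL'|$, then by (U2) their average size would be at most $2p^2|\cL|+3\theta p^2n$. So Hall's condition holds.

(b) Note that $ps\ge\theta^{-1/2}\ge k^{150}$. By (U1) we can choose $i,X,Y$ with at least $ps^2/(2k)$ edges of color $i$ between $X$ and $Y$. By convexity, at least $p^2s^3/(16k^2)$ paths $xyx'$ of color $i$ have $x,x'\in X$ and $y\in Y$. Let $\Gamma$ consist of the pairs $xx'$ that lie in at least $p^2s/(16k^2)$ of them. The other pairs account for at most $p^2s^3/(32k^2)$ paths, so (U2) with $\Delta=s$ gives
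\[ p^2s^3/(32k^2)\le3p^2s\,e(\Gamma)+\sqrt\theta p^2s^3. \]
Hence $e(\Gamma)\ge s^2/(200k^2)$. Since $\ell s^{1/\ell}\le\max\{3\ell,\sqrt s\log s\}$, the Bondy--Simonovits theorem gives the cycles in $\Gamma$. Part (a) turns them into cycles of color $i$ and twice the length.
\end{proof}

\begin{lemma}\label{lem:abs}
In a $(p,k,\theta)$-uniform graph on $n$ vertices, every set $S$ of size at least $n/2$ contains sets $B\subseteq A$ with $|B|\ge n/k^{120}$, such that $A\sm Z$ has a partition into at most $9$ cycles for every $Z\subseteq B$.
\end{lemma}

We call $A$ an \emph{absorber} with \emph{reservoir} $B$.

\begin{proof}
Take $i,X,Y,\Gamma$ from Lemma~\ref{lem:cycles}(b). Splitting $Y$ at random gives parts $Y_1,Y_2$ such that every edge of $\Gamma$ has at least $p^2n/k^3$ common neighbors of color $i$ in each part. Fix a cycle of length $2\lfloor n/k^4\rfloor$ in $\Gamma$. We call its edges \emph{slots} and denote the set of slots by $\Sigma$. A common neighbor of color $i$ is said to \emph{fill} the slot. By Lemma~\ref{lem:cycles}(a), either of $Y_1,Y_2$ can fill all slots with distinct vertices. In particular $|Y_2|\ge|\Sigma|$.

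Let $F$ be the bipartite graph joining each slot to the vertices of $Y_2$ that fill it. Give each edge of $F$ weight $1/(p^2n^2)$, so that the total weight is at least $k^{-7}$. By (U2), the weight $w$ between sets of sizes $xn$ and $yn$ is at most $2xy+2\theta(x+y)$. If $zn$ vertices on one side have degree above $10p^2n$, then the weight at these vertices lies between $10z$ and $2z+4\theta$, and so it is at most $5\theta$. Delete all such edges on both sides. Now $F$ has maximum degree at most $10p^2n$, and by averaging, the weight between $\Sigma$ and some $|\Sigma|$-subset of $Y_2$ is at least $k^{-11}/2$.

Choose $\Sigma'\subseteq\Sigma$ and $Y'\subseteq Y_2$ of equal size $mn>0$ so as to maximize
\[ \Lambda=\big(w(\Sigma',Y')-4\theta m\big)/m^{7/4}. \]
Then $k^{-12}\le\Lambda\le2m^{1/4}$, so $m\ge k^{-49}$ and $\Lambda m^{3/4}\ge k^{-49}$. Let $\Sigma''\subseteq\Sigma'$ and $Y''\subseteq Y'$ both have size $xmn$, where $0<x\le1/2$. By maximality, and by averaging over subsets of $Y'$ for the second bound,
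\[ w(\Sigma'',Y'')\le\Lambda(xm)^{7/4}+4\theta xm,\qquad w(\Sigma'\sm\Sigma'',Y')\le\Lambda m^{7/4}(1-x)^{3/4}+4\theta m. \]
We subtract these from $w(\Sigma',Y')$ and use $1-(1-x)^{3/4}-x^{7/4}\ge x/7$. With $\sigma=k^{-50}$ we obtain
\begin{equation}\label{eq:exp}
e_F(\Sigma'',Y'\sm Y'')\ge\sigma p^2n|\Sigma''|.
\end{equation}
The same holds with the two sides exchanged.

Keep each element of $\Sigma'\cup Y'$ with probability $\sigma/40$. This gives sets $\Sigma^*\subseteq\Sigma'$ and $Y^*\subseteq Y'$ of size at least $n/k^{100}$, in which every vertex of $F$ has fewer than $\sigma p^2n$ neighbors. Choose $\Sigma_0\subseteq\Sigma^*$ and $B\subseteq Y^*$ of size $b=\lceil n/k^{120}\rceil$. Fill the slots outside $\Sigma'\sm\Sigma_0$ with distinct vertices of $Y_1$. Let $A$ consist of these vertices, the ends of all slots, and $Y'$.

Given $Z\subseteq B$, apply Lemma~\ref{lem:cycles}(b) to $Y^*\sm Z$. By adding at most one monochromatic cycle and at most seven single vertices, we extend $Z$ to a set $Z'\subseteq Y^*$ of size exactly $b$. It remains to match $\Sigma'\sm\Sigma_0$ with $Y'\sm Z'$ in $F$, since then $A\sm Z'$ is spanned by one cycle of color $i$.

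If this is impossible, there are subsets $\Sigma''$ and $Y_0$ of these two sets with no edges between them and $|\Sigma''|+|Y_0|=mn-b+1$. By symmetry assume $|\Sigma''|\le|Y_0|$, so that $0<|\Sigma''|\le mn/2$. Fewer than $|\Sigma''|$ vertices of $Y'$ lie outside $Y_0\cup Z'$. Thus \eqref{eq:exp} gives $e_F(\Sigma'',Z')\ge\sigma p^2n|\Sigma''|$, contrary to the choice of $Y^*$.
\end{proof}

\subsection{Properties of random graphs}

\begin{lemma}\label{lem:random}
There is $\xi=\xi(r)>0$ such that for fixed $\beta\in(0,1)$ and large $C$, w.h.p.\ $G$ has the following properties.
\begin{enumerate}[label=(P\arabic*),nosep]
\item Disjoint sets $X,Y$ satisfy $\frac12p|X||Y|\le e(X,Y)\le\frac32p|X||Y|$ if $|X|,|Y|\ge36\log n/p$, or if $|X|\ge24/(\beta p)$ and $|Y|\ge\beta n$.
\item Every $r$-coloring of $G$ is $(p,1000r,\eps^2)$-uniform, and any two vertices have at most $2p^2n$ common neighbors.
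\item Every $r$-set $T$ satisfies $\mu/2\le|N^*(T)|\le2\mu$.
\item If $t\le\xi/p$ distinct $r$-sets $T$ satisfy $|N^*(T)\cap Y|\ge\gamma\mu/4$, then $|Y|\ge\xi\mu t$.
\item If $|S|\le\log^2n$, then at most $(2r+1)|S|$ vertices outside $S$ have more than $r$ neighbors in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (P1) is \cite[Lemma 3.8]{KMNSS}, and it implies (U1). When $\cL$ is a matching, the sum in (U2) is binomial with mean $p^2|\cL||Y|$. By \eqref{eq:tail} and a union bound, w.h.p.\ it is always at most $2p^2|\cL||Y|+3(|\cL|+|Y|)\log n$. A general $\cL$ splits into at most $2\Delta$ matchings, and $p^2n\ge C\log n$, so (U2) follows. The codegree bound and (P3) follow from Chernoff's inequality.

For (P4), split $U$ in advance into $h=16r/\gamma$ equal parts. W.h.p.\ each $N^*(T)$ has at most $2\mu/h$ vertices in each part. We use \cite[Lemma 3.10]{KMNSS}, which states the following. Let $\lambda\in(0,1)$, and let $L$ be a fixed set of at least $50r\log n/(\lambda^2p^r)$ vertices. Then w.h.p., for any $t\le\lambda^2/p$ distinct $r$-sets disjoint from $L$, the union of their common neighborhoods in $L$ has size $(1\pm\lambda)t|L|p^r$. We apply this to every part, with $\lambda=\gamma/32$.

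Each $T$ in (P4) meets at most $r$ parts, and these contain at most $\gamma\mu/8$ vertices of $N^*(T)$. So some part $L$ disjoint from $T$ has $|N^*(T)\cap Y\cap L|\ge\gamma\mu/(8h)$. The same $L$ serves $t'\ge t/h$ of the sets $T$. For these, the sum of the sizes of the sets $N^*(T)\cap L$ exceeds the size of their union by at most $2\lambda t'\mu/h$. Hence $|Y|\ge\gamma\mu t'/(16h)$, and $\xi=\min\{\lambda^2,\gamma/(16h^2)\}$ works.

Finally, (P5) fails for some $s$-set with probability at most $n^s\big(n(sp)^{r+1}\big)^{(2r+1)s}\le n^{-s}$.
\end{proof}

From now on we assume that $G$ has these properties, with $\beta=(1000r)^{-120}/(4r)$.

\begin{lemma}\label{lem:thin}
Let $Z_1,Z_2,\dots$ be independent random sets, each meeting every $N^*(T)$ in at most $4r$ vertices. If $\sum_j\Pr[v\in Z_j]\le\nu/8$ for every vertex $v$, then $\bigcup_jZ_j$ is thin with probability $1-o(1)$.
\end{lemma}

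\begin{proof}
By (P3) and \eqref{eq:tail}, a given $T$ fails with probability at most $e^{-\nu\mu/(8r)}\le n^{-r-1}$.
\end{proof}

\section{All but $O(1/p)$ vertices -- proof of Lemma \ref{lem:bulk}}\label{sec:bulk}

Fix a coloring and let $k=1000r$. Lemma~\ref{lem:abs} gives an absorber $A$ disjoint from $U$, with a reservoir $B$ of size $n/k^{120}$. As long as $s\ge\eps n$ vertices outside $A\cup U$ are uncovered, Lemma~\ref{lem:cycles}(b) finds among them a monochromatic cycle of length at least $s/(10^5k^2)$. After $O(k^2\log(1/\eps))=O(r^2\log r)$ such cycles, the set $W$ of uncovered vertices outside $A$ satisfies $U\subseteq W$ and $|W|\le2\eps n$.

We cover $W$ through $B$, adapting \cite[Section 4]{KMNSS}. Let $m=\lceil96rk^{120}/p\rceil$. By (P1), fewer than $m$ vertices of $W$ have fewer than $p|B|/2$ neighbors in $B$. Put them into $Q$. Split the other vertices into sets $W_1,\dots,W_r$, where each vertex of $W_i$ sends at least $p|B|/(2r)$ edges of color $i$ to $B$. Let $\Gamma_i$ be the graph on $W_i$ in which two vertices are adjacent if they have at least $p^2n/k^{400}$ common neighbors of color $i$ in $B$.

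\begin{claim}\label{cl:gamma}
Among any $5r$ disjoint $m$-subsets of $W_i$, two are joined by an edge of $\Gamma_i$. Every $S\subseteq W_i$ with $|S|\ge m$ spans at least $|S|^2/k^{122}$ edges of $\Gamma_i$.
\end{claim}

\begin{proof}
An $m$-subset of $W_i$ sends at least $pm|B|/(2r)$ edges of color $i$ to $B$. By (P1), these reach more than $|B|/(4r)$ vertices. Suppose that $5r$ such subsets have no edges of $\Gamma_i$ between them. Then the pairwise intersections of their neighborhoods in color $i$ have total size at most $\binom{5r}2m^2p^2n/k^{400}<|B|/4$. The union of these neighborhoods is then larger than $B$, which is absurd.

For the second statement, convexity gives at least $|B|p^2|S|^2/(16r^2)$ paths of color $i$ and length two with ends in $S$ and middle vertex in $B$. A non-edge of $\Gamma_i$ accounts for fewer than $p^2n/k^{400}$ of them, and by (P2) an edge accounts for at most $2p^2n$.
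\end{proof}

\begin{claim}\label{cl:ham}
Every induced subgraph $\Gamma$ of $\Gamma_i$ with minimum degree at least $D=50r^2m$ can be partitioned into fewer than $5r$ cycles.
\end{claim}

\begin{proof}
Let $t=5r$ and $\kappa=tm$, so that $D=2t\kappa$ and $\alpha(\Gamma)\le\kappa$. Take the largest $j\le t$ for which $V(\Gamma)$ splits into a set $S$ of size at most $(j-1)\kappa$ and non-empty sets $V_1,\dots,V_j$ with no edges between them. The degree condition gives $|V_l|>\kappa$ for all $l$, so $j<t$ by Claim~\ref{cl:gamma}. By maximality, each $\Gamma[V_l]$ is $\kappa$-connected. Every vertex of $S$ has at least $\kappa$ neighbors in some $V_l$, and we add it to that set. The enlarged sets are still $\kappa$-connected, and hence Hamiltonian by the Chv\'atal--Erd\H os theorem.
\end{proof}

Repeatedly move into $Q$ any vertex whose degree in what remains of $\Gamma_i$ is below $D'=16D/\nu$. The set $S$ removed from $\Gamma_i$ spans at most $D'|S|$ edges, so $|S|\le k^{122}D'$ by Claim~\ref{cl:gamma}. Thus $|Q|\le K/p$ for some $K=K(r)$. Form $P$ by keeping each vertex of $W\sm Q$ with probability $\nu/8$. By Lemma~\ref{lem:thin} and Chernoff's inequality, we can choose $P$ to be thin and to contain at least $D$ of the $\Gamma_i$-neighbors of every vertex in $W_i\sm Q$, for every $i$.

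Now let $Q\subseteq Z\subseteq(Q\cup U)\sm P$, and note that $Z\subseteq W$. Claim~\ref{cl:ham} partitions each $\Gamma_i-Z$ into fewer than $5r$ cycles. These cycles have at most $2\eps n$ edges in total, so Lemma~\ref{lem:cycles}(a) turns them into disjoint monochromatic cycles of $G$ whose other vertices lie in $B$. What is left of $A$ has a partition into at most $9$ cycles. \qed

\section{Small independence number -- the upper bound in Theorem \ref{thm:alpha}}\label{sec:alpha}

Let $H$ be an $r$-colored graph with independence number at most $\alpha$, and put $k=1000\alpha r$. We abbreviate $\alpha(H[S])$ to $\alpha(S)$. If $\alpha(S)\le a$, then by the Tur\'an and Erd\H os--Gallai theorems $S$ spans a monochromatic cycle on at least $|S|/(4ar)$ vertices. Hence, for $x\ge2$,
\begin{equation}\label{eq:greedy}
O(ar\log x)\text{ disjoint monochromatic cycles cover all but at most }|S|/x\text{ vertices of }S.
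\end{equation}
Our plan is to pay for each use of \eqref{eq:greedy} by lowering the independence number of the uncovered set by $\Omega(a)$. We do this by covering the neighborhood of a suitable independent set.

\subsection{Systems of independent sets}

A \emph{system of width $a$} is a family $\cJ$ of disjoint independent $a$-sets, each with a fixed ordering. We write $V(\cJ)$ for its union.

\begin{lemma}\label{lem:system}
Let $1\le s\le|R|$. There are $a\ge1$ and $X\subseteq R$ with $|X|\le s$, such that $\alpha(R\sm X)\le4a$ and $R\sm X$ contains a system of width $a$ with at least $s/k^3$ members.
\end{lemma}

\begin{proof}
Let $b\le\alpha$ be the largest power of two such that $R$ contains at least $s/b^3$ disjoint independent $b$-sets. Let $X$ be the union of a maximal family of disjoint independent $2b$-sets in $R$. Then $|X|<s/(4b^2)$ and $\alpha(R\sm X)<2b$. Fewer than $s/(2b^3)$ of the $b$-sets have more than half of their vertices in $X$. So $a=\lceil b/2\rceil$ works.
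\end{proof}

\begin{lemma}\label{lem:flex}
Let $\cI$ be a system of width $a$ with $M\ge k^{500}$ members and $\alpha(V(\cI))\le4a$. There are a set $F\subseteq V(\cI)$ and a system $\cJ$ in $F$, of width $\lceil a/4\rceil$ and with at least $M/k^{130}$ members, such that $F\sm Z$ has a partition into $O(ar)$ cycles for every $Z\subseteq V(\cJ)$.
\end{lemma}

\begin{proof}
Let $V=V(\cI)$. Call a vertex \emph{low} if its degree in $H[V]$ is less than $M/100$. There are at most $4a(M/100+1)\le|V|/10$ low vertices. So we can choose $M'=\lfloor M/k^{128}\rfloor$ members of $\cI$ whose union $V'$ has at most $|V'|/10$ low vertices. We shall find disjoint sets $P_j\subseteq V'$, and disjoint absorbers $A_j\subseteq V\sm V'$ of size at most $|V|/k^3$, until the $P_j$ cover half of $V'$. Each $P_j$ will have at least $0.9|V'|/(1000ar)$ vertices, so there are at most $600ar$ steps.

At step $j$, let $V''$ be the set of vertices of $V'$ that are neither low nor in an earlier $P_l$. Then $|V''|\ge0.4|V'|$. Each vertex of $V''$ has at least $M/200$ neighbors in $V$ outside $V'$ and the earlier absorbers. Put $d=1/(200ar)$. For some color $i$, at least $d|V|/2$ of these outside vertices send at least $d|V''|/2$ edges of color $i$ to $V''$. Any $\lfloor|V|/k^3\rfloor$ of them induce a $(1,k,k^{-300})$-uniform graph, by Tur\'an's theorem. Lemma~\ref{lem:abs} finds among them an absorber $A_j$ with a reservoir $B_j$ of size at least $|V|/k^{124}\ge k^4|V'|$.

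We now use dependent random choice \cite{FS}. Call a pair in $V''$ \emph{bad} if it has fewer than $|V'|$ common neighbors of color $i$ in $B_j$. Let $P$ be the neighborhood in color $i$, within $V''$, of a random vertex of $B_j$. Then $|P|\ge|V'|/(1000ar)\ge|V'|/k$. The expected number of bad pairs in $P$ is at most $|V'|^2/k^4$, so we can fix $P$ with at most $|P|^2/200$ bad pairs. Delete the vertices lying in more than $|P|/10$ of them, and call the rest $P_j$. Then $|P_j|\ge0.9|P|$.

Suppose that at most $|V'|/(2k)\le|P|/2$ vertices are removed from $P_j$. By Dirac's theorem, the remaining ones have a cyclic order in which no consecutive pair is bad. We greedily make this a cycle of color $i$ using vertices of $B_j$, and partition the rest of $A_j$ into at most $9$ cycles.

Let $F=\bigcup_j(P_j\cup A_j)$. At least a third of the $M'$ chosen members have at least $a/4$ vertices in $\bigcup_jP_j$. Take $\lceil a/4\rceil$ such vertices from each of $\lfloor M'/(2k)\rfloor$ of these members to form $\cJ$. Then $|V(\cJ)|\le|V'|/(2k)$, as required.
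\end{proof}

Let $\cJ$ be a system of width $a$. A \emph{label} is a pair $\ell=(c,i)\in[a]\times[r]$. For $v\notin V(\cJ)$, let $N_\ell(v)$ be the set of members of $\cJ$ whose $c$-th vertex is joined to $v$ in color $i$. A member of $N_\ell(v)\cap N_\ell(w)$ is an \emph{$\ell$-link} for $v$ and $w$. Its $c$-th vertex is the middle of a path of color $i$ from $v$ to $w$. Thus a cyclic sequence of vertices, with distinct $\ell$-links for consecutive pairs, gives a monochromatic cycle.

\begin{lemma}\label{lem:dom}
Let $\cJ$ be a system of width $a$, and let $A$ be a set of $N$ vertices disjoint from $V(\cJ)$. For $I\in\cJ$, let $A(I)$ be the set of vertices of $A$ with a neighbor in $I$.
\begin{enumerate}[label=(\alph*),nosep]
\item If $|\cJ|\ge kN^3$, then for some $I$ there are at most $ar$ disjoint monochromatic cycles in $A(I)\cup V(\cJ)$ that cover $A(I)$.
\item If $|\cJ|\ge k^2N$, the same holds with at most $k^2N^{7/8}$ vertices of $A(I)$ left uncovered.
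\end{enumerate}
\end{lemma}

\begin{proof}
There are $q=ar\le k/1000$ labels. Choose $I\in\cJ$ uniformly at random, and split $A(I)$ into sets $A_\ell$ such that $I\in N_\ell(v)$ for all $v\in A_\ell$.

(a) The expected number of pairs that lie in one $A_\ell$ but have fewer than $N$ $\ell$-links is at most $qN^3/|\cJ|<1$. If there is no such pair, each $A_\ell$ can be made into a cycle greedily.

(b) For $v\in A_\ell$ write $d(v)=|N_\ell(v)|$. Let $\delta=N^{-1/8}$ and $\tau=kN^{1/8}$. The following three quantities have expectations at most $qN/|\cJ|$, $q\delta N$ and $qN^2\tau/|\cJ|$, respectively. By Markov's inequality we can therefore fix $I$ such that
\begin{itemize}[nosep]
\item $\sum_{v\in A(I)}1/d(v)\le1/16$;
\item at most $4qN^{7/8}$ vertices have $d(v)<\delta|\cJ|$, and we discard these;
\item at most $N\tau$ pairs lie in one $A_\ell$ but have fewer than $\tau$ $\ell$-links.
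\end{itemize}
Split $\cJ$ at random into $\cJ^1$ and $\cJ^2$. By Chernoff's inequality, we may assume that each set $N_\ell(v)$ or $N_\ell(v)\cap N_\ell(w)$ of size at least $\tau$ has at least a quarter of its elements in each part.

Go through the values $D=2^j\delta|\cJ|$, $j\ge0$, in increasing order. For each $\ell$, regard the vertices of $A_\ell$ with $D\le d(v)<2D$ as trivial paths. Merge two of these paths whenever two of their ends have an unused $\ell$-link in $\cJ^1$. At most $D/8$ vertices have $d(v)<2D$, so at most $D/8$ links have been used so far, over all labels. When no merge is possible, take one end $v$ of each path. The sets of unused elements of $N_\ell(v)\cap\cJ^1$ are disjoint, and each has size at least $D/8$. So there are at most $8|\cJ|/D$ paths. Summing over $D$ gives at most $16N^{1/8}$ paths for each label.

Let $y=\lfloor\sqrt{N\tau}\rfloor+1$. Discard the paths with fewer than $2y$ vertices of $A$, and order the other paths of each label cyclically. As $y^2>N\tau$, one of the last $y$ vertices of each path and one of the first $y$ vertices of the next have at least $\tau/4$ $\ell$-links in $\cJ^2$. We need at most $16qN^{1/8}\le\tau/4$ links in total, so they can be chosen distinct. This gives at most one cycle for each label. At most $4qN^{7/8}+32qyN^{1/8}\le k^2N^{7/8}$ vertices are lost.
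\end{proof}

\subsection{The covering procedure}

We run the following procedure twice. Its input is a set $R_1$, a function $f$, a delay $m$ and a threshold $n_0$. Round $t$ takes place if $|R_t|>n_0$. In both runs we will have $s_t:=f(|R_t|)\ge k^{503}$.
\begin{enumerate}[nosep]
\item Lemmas~\ref{lem:system} and~\ref{lem:flex}, applied to $R_t$ and $s_t$, give $a_t$, $X_t$, a set $F_t\subseteq R_t\sm X_t$, and a system $\cJ_t$ with $|\cJ_t|\ge s_t/k^{133}$.
\item Cover all but $s_t$ vertices of $R_t\sm(X_t\cup F_t)$ by $O(a_tr\log k)$ disjoint cycles inside this set, in a way specified below. Let $A_t$ consist of $X_t$ and the uncovered vertices, so that $|A_t|\le2s_t$.
\item If $t\le m$, put $R_{t+1}=A_t$. Otherwise apply Lemma~\ref{lem:dom} to $\cJ_{t-m}$ and $A_t$, and put $R_{t+1}=A_t\sm A_t(I)$. Vertices of $A_t(I)$ that the cycles miss are \emph{lost}.
\end{enumerate}
At the end we partition what remains of each $F_t$ into $O(a_tr)$ cycles.

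The independent set $I\subseteq R_{t-m}$ in step 3 has no edges to $R_{t+1}$. Therefore $\alpha(R_{t+1})\le\alpha(R_{t-m})-a_{t-m}/4$. Summing over $t$, and bounding each of the last $m$ values $a_t$ by $\alpha(R_1)$, we get
\begin{equation}\label{eq:sum}
\sum_ta_t\le(5m+4)\alpha(R_1).
\end{equation}
For constant $m$, the procedure thus uses $O(\alpha(R_1)r\log k)$ cycles. They cover all of $R_1$ except the lost vertices and at most $n_0$ others.

\begin{claim}\label{cl:pass}
If $|S|=N\ge k^{800}$, then $O(\alpha(S)r\log k)$ disjoint monochromatic cycles in $S$ cover all but at most $N^{9/10}$ of its vertices.
\end{claim}

\begin{proof}
Take $R_1=S$, $f(x)=x/k^{140}$, $m=1$ and $n_0=N^{7/8}$. Step 2 is done by \eqref{eq:greedy}. Since $|A_t|\le4s_{t-1}/k^{140}\le|\cJ_{t-1}|/k^2$, Lemma~\ref{lem:dom}(b) applies in step 3. By \eqref{eq:sum} there are at most $k$ rounds. So at most $(k^3+1)N^{7/8}\le N^{9/10}$ vertices remain uncovered.
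\end{proof}

Now take $R_1=V(H)$, $f(x)=x^{9/10}$, $m=40$ and $n_0=k^{1000}$. Step 2 is done by Claim~\ref{cl:pass}; if the set has fewer than $k^{800}$ vertices, there is nothing to do. We have $|R_{t+1}|\le|A_t|\le|R_t|^{0.95}$, and so $|A_t|\le|R_{t-40}|^{1/8}$. It follows that $|\cJ_{t-40}|\ge k|A_t|^3$. Hence Lemma~\ref{lem:dom}(a) applies and no vertex is lost. By \eqref{eq:greedy}, the last $k^{1000}$ vertices need only $O(\alpha r\log k)$ further cycles. \qed

\section{Covering a set of size $O(1/p)$ -- proof of Lemma \ref{lem:small}}\label{sec:small}

\subsection{Proof overview}

Following \cite{KMNSS}, we define a colored auxiliary graph $H$ of independence number $O(r)$ whose edges stand for monochromatic paths in $G$, and we use Haxell's theorem to make these paths disjoint. The paths are grown as in the towers of \cite{KMNSS} and their simplification in \cite{BKS}. At the threshold we must allow them to have logarithmic length. We therefore define $H$ through the sets that the paths are able to avoid.

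Asking for a partition creates a second difficulty. All common neighbors of an $r$-set in $Q$ may themselves belong to $Q$. The paths then have to use vertices of $Q$, and this changes the set that is still to be covered. We arrange $Q$ into levels, in such a way that the paths starting in one level disturb only the earlier levels, and we cover the levels in reverse order. Only $O(r)$ levels require Theorem~\ref{thm:alpha}. All others are threaded onto $O(r^2)$ cycles from which vertices can be dropped freely.

\subsection{The auxiliary graph}

Fix a coloring of $G$ and let $L=2\lceil\log n\rceil$.

\begin{definition}
A set $Y$ is \emph{admissible} for vertices $v\ne w$ if every $r$-set $T$ with $|N^*(T)\cap Y|\ge\gamma\mu$ is contained in $Y\sm\{v,w\}$. A path is \emph{light} if its interior lies in $U$, has at most $L$ vertices, and meets every $N^*(T)$ in at most $2r+2$ vertices. We join $v$ and $w$ in $H$ by an edge of color $i$ if, for every admissible $Y$, some light $v$--$w$ path of color $i$ has its interior disjoint from $Y$. If several colors qualify, we choose one.
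\end{definition}

\begin{claim}\label{cl:indep}
The independence number of $H$ is at most $4r$.
\end{claim}

\begin{proof}
Suppose that $X\cup X'$ is independent, where $X$ and $X'$ are disjoint sets of size $2r-1$. For each pair $v,w$ in $X\cup X'$ and each color $i$, fix an admissible set $Y(v,w,i)=Y(w,v,i)$ that meets the interior of every light $v$--$w$ path of color $i$.

Call a sequence $u_1,\dots,u_j$ of distinct vertices of $U\sm X$ \emph{good} if there are distinct $v_1,\dots,v_r\in X$ such that the following hold.
\begin{enumerate}[label=(G\arabic*),nosep]
\item For each color $i$ there is $h\le j$ such that $v_iu_h\dots u_j$ is a path of color $i$, and $u_h,\dots,u_j$ lie outside $Y(v_i,w,i)$ for every $w$.
\item Every vertex outside $X$ has at most $r+1$ neighbors in the sequence, and $u_j$ has at most $r$. Each of $u_2,\dots,u_j$ has fewer than $r$ neighbors in $X$.
\end{enumerate}
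By (G2), the sequence meets every $N^*(T)$ in at most $r+1$ vertices.

Given a good sequence with $j<L/2$, let $T=\{u_j\}\cup(X\sm\{v_1,\dots,v_r\})$. For the empty sequence, let $T$ be any $r$-subset of $X$. We claim that at least $\mu/4$ vertices $z\in N^*(T)$ extend the sequence to a good one.

First exclude all $z$ in the sets $Y(x,w,i)$ with $x\in T\cap X$ and, if $j\ge1$, in the sets $Y(v_i,w,i)$. There are at most $4r^3$ such sets. Each contains fewer than $\gamma\mu$ vertices of $N^*(T)$ by admissibility, since $x\in T$ in the first case and $u_j\notin Y(v_i,w,i)$ in the second. This excludes at most $\mu/8$ vertices.

Next let $B$ consist of $X$, the sequence, and all vertices with more than $r$ neighbors in the sequence. Exclude all $z$ that lie in $B$ or have a neighbor in $B\sm T$. By (P5), $|B|=O_r(\log n)$, and any $r+1$ vertices have $O_r(1)$ common neighbors. So this also excludes at most $\mu/8$ vertices. By (P3), at least $\mu/4$ vertices $z$ remain, and they all preserve (G2).

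Each of the $r$ edges from $T$ to such a $z$ ends a monochromatic path from $X$ to $z$. It is either a single edge $xz$ with $x\in X$, or an edge $u_jz$ of some color $i$ that prolongs the path from $v_i$. These $r$ paths start at distinct vertices. If two of them, starting at $v$ and $w$, had the same color $i$, their union would contain a light $v$--$w$ path of color $i$ with interior outside $Y(v,w,i)$. Hence all $r$ colors occur, and (G1) holds for the extended sequence.

Let $E_j$ be the set of last vertices of good sequences of length $j$. Different last vertices give different sets $T$, so (P4) yields
\[ |E_{j+1}|\ge\xi\mu\min\{|E_j|,\lfloor\xi/p\rfloor\}. \]
Thus $|E_{L/2}|\ge\xi\mu\lfloor\xi/p\rfloor\ge72\log n/p$. The same holds for the set $E'_{L/2}$ obtained from $X'$. By (P1) there is an edge between these two sets, say of color $i$. Together with the two paths of color $i$ from (G1), it forms a walk from some $v\in X$ to some $w\in X'$. This walk contains a light path with interior outside $Y(v,w,i)$, a contradiction.
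\end{proof}

\subsection{Turning auxiliary edges into paths}

For a set $S$, let $\bl(S)$ be the smallest set $B$ that contains every $r$-set $T$ with $|N^*(T)\cap(S\cup B)|\ge\gamma\mu/4$. We think of it as the set of vertices blocked by $S$. It is obtained by adding such $r$-sets one at a time. It is monotone in $S$, and it is empty if $|S|<\gamma\mu/4$. After $t\le\xi/p$ additions, (P4) gives $\xi\mu t\le|S|+rt$, so $t\le2|S|/(\xi\mu)$. Consequently
\begin{equation}\label{eq:bl}
|\bl(S)|\le2r|S|/(\xi\mu)\qquad\text{whenever }|S|\le\xi^2\mu/(4p).
\end{equation}

\begin{claim}\label{cl:real}
Fix $\Delta$ and let $C$ be large. Let $\cE$ be a set of edges of $H[Q]$ with maximum degree at most $\Delta$, and let $P'$ be a union of at most $50r$ thin sets. For each $e\in\cE$, let $S_e$ be a set such that $\bl(S_e)$ contains neither end of $e$. Then each $e$ can be replaced by a path of $G$ with the same ends and color, and with interior in $U\sm(P'\cup S_e)$. Moreover, the interiors can be chosen disjoint and with a thin union.
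\end{claim}

\begin{proof}
Take $M=\lceil8/\nu\rceil$ copies of each edge. To a copy of $e$ assign the family of $L$-sets that contain the interior of a light path for $e$ avoiding $P'\cup S_e$. We verify the condition of Theorem~\ref{thm:hax}.

Consider any $x\ge1$ copies and any set $Y_0$ with $|Y_0|\le2Lx$. Since $x\le M\Delta K/p$ and $C$ is large, \eqref{eq:bl} applies and gives $|\bl(Y_0)|<x/(M\Delta)$. So one of these copies, of an edge $e$ say, has no end in $\bl(Y_0)$. Put
\[ Y=P'\cup S_e\cup\bl(S_e)\cup Y_0\cup\bl(Y_0). \]
The set $P'$ meets each $N^*(T)$ in fewer than $\gamma\mu/4$ vertices. Therefore every $T$ with $|N^*(T)\cap Y|\ge\gamma\mu$ lies in $\bl(S_e)$ or in $\bl(Y_0)$. Thus $Y$ is admissible for the ends of $e$, and the family of $e$ has a member disjoint from $Y_0$.

Theorem~\ref{thm:hax} gives $M$ light paths for each edge, with all interiors disjoint. Choose one of the $M$ paths at random for each edge, and apply Lemma~\ref{lem:thin}.
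\end{proof}

\subsection{Levels}

We now work in $H[Q]$ and use the notation of Section~\ref{sec:alpha}, with $\alpha=4r$ and $k=1000\alpha r$. Put
\[ \eta=\frac1{2\alpha^2r},\quad s=\frac2\eta,\quad M=\Big\lceil\frac{16}\nu\Big\rceil,\quad\zeta=\frac{\eta^{\alpha rs+2}}{2M},\quad\delta=\frac{\zeta\nu}{k^{135}},\quad n_0=\frac{k^{504}}{\nu\delta}. \]
All of these depend only on $r$.

\begin{claim}\label{cl:anchor}
Let $\cJ$ be a system of width $a$, and let $A$ be disjoint from $V(\cJ)$ with $|A|\le\zeta|\cJ|$. There are disjoint sets $D_\ell\subseteq A$, one for each label, and graphs $\Gamma_\ell$ on them such that:
\begin{enumerate}[label=(\roman*),nosep]
\item the ends of each edge of $\Gamma_\ell$ have at least $M|A|$ $\ell$-links, and $\alpha(\Gamma_\ell)<s$;
\item $D_\ell$ has $\min\{s,|D_\ell|\}$ vertices, called \emph{anchors}, that are adjacent in $\Gamma_\ell$ to all other vertices;
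\item $\alpha(A\sm\bigcup_\ell D_\ell)\le\alpha(A\cup V(\cJ))-a$.
\end{enumerate}
\end{claim}

\begin{proof}
Start with $\cJ'=\cJ$ and no anchors. Suppose that some label $\ell$ has fewer than $s$ anchors, and some $v\in A$ that is not yet an anchor has $|N_\ell(v)\cap\cJ'|\ge\eta|\cJ'|$. Then make $v$ an anchor in $D_\ell$, and replace $\cJ'$ by $\cJ'\cap N_\ell(v)$. This stops after at most $\alpha rs$ steps, with $|\cJ'|\ge\eta^{\alpha rs}|\cJ|$. Now add each remaining $v$ that has $|N_\ell(v)\cap\cJ'|\ge\eta|\cJ'|$ for some $\ell$ to one such $D_\ell$. Note that this $\ell$ already has $s$ anchors.

Join two vertices of $D_\ell$ if they have at least $\eta^2|\cJ'|/2\ge M|A|$ $\ell$-links in $\cJ'$. Anchors satisfy $N_\ell(v)\supseteq\cJ'$, which gives (ii). If $s$ vertices were independent in $\Gamma_\ell$, their sets $N_\ell(v)$ would cover more than $(s\eta-\binom s2\eta^2/2)|\cJ'|\ge|\cJ'|$ members of $\cJ'$. This proves (i). Finally, an independent set in $A\sm\bigcup_\ell D_\ell$ has neighbors in at most $\alpha^2r\eta|\cJ'|<|\cJ'|$ members of $\cJ'$. So some member extends it, which gives (iii).
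\end{proof}

We split $Q$ into \emph{levels} $\Lambda_1,\Lambda_2,\dots$ such that, writing $S_j=\bigcup_{j'\ge j}\Lambda_{j'}$,
\begin{equation}\label{eq:level}
\Lambda_j\cap\bl(S_j)=\emptyset\qquad\text{for all }j.
\end{equation}
During the construction, $S$ is the set of vertices not yet in a level. Stage $t$ starts with a set $R_t\subseteq S$, where $R_1=Q$, and every vertex of $S\sm R_t$ belongs to some set $D_\ell$ found earlier. The stage has four steps.
\begin{enumerate}
\item While $|S|>2|R_t|$, make $(S\sm R_t)\sm\bl(S)$ the next level. By \eqref{eq:bl}, this at least halves $|S\sm R_t|$ each time.
\item If $|R_t|\le n_0$, then $\bl(S)=\emptyset$. Make $R_t$ and $S\sm R_t$ the last two levels, and stop.
\item Otherwise apply Lemma~\ref{lem:system} to $R_t\sm\bl(S)$ with parameter $\delta|R_t|$. It gives $a_t$, $X_t$ and a system in $V_t=R_t\sm(\bl(S)\cup X_t)$. Make $V_t$ the next level. Keep each member of the system with probability $\nu/8$. By Lemma~\ref{lem:thin}, we obtain a subsystem with at least $\nu\delta|R_t|/k^4$ members whose union is thin. Lemma~\ref{lem:flex} then gives a thin set $F_t\subseteq V_t$ and a system $\cJ_t$ in $F_t$ with $|\cJ_t|\ge\nu\delta|R_t|/k^{134}$.
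\item Let $A_t=R_t\sm V_t$. By \eqref{eq:bl}, $|A_t|\le2\delta|R_t|$. If $t=1$, put $R_2=A_1$. Otherwise $|A_t|\le4\delta^2|R_{t-1}|\le\zeta|\cJ_{t-1}|$. Apply Claim~\ref{cl:anchor} to $\cJ_{t-1}$ and $A_t$, and put $R_{t+1}=A_t\sm\bigcup_\ell D_\ell$.
\end{enumerate}
The levels $V_t$, and the level $R_t$ in step 2, are called \emph{blocks}. The other levels together consist of the sets $D_\ell$ from all stages.

By (iii) we have $\alpha(R_{t+1})\le\alpha(R_{t-1})-\lceil a_{t-1}/4\rceil$. Hence there are at most $2\alpha+2$ stages, and $\sum_ta_t\le9\alpha$. In total there are $O(r^2)$ sets $D_\ell$ and $O(r\log n)$ levels.

\subsection{Building the cycles}

For each set $D_\ell$ and each level, greedily split the non-anchor vertices in their intersection into $M$-cliques of $\Gamma_\ell$. By Ramsey's theorem, only $O_r(1)$ \emph{loose} vertices remain each time. There are thus $O_r(\log n)$ loose vertices and anchors in total, and so they form a thin set. Choose two \emph{ports} at random in every clique. By Lemma~\ref{lem:thin}, we may assume that the set of all ports is thin. The vertices of $P$ and of the sets $F_t$, the ports, the anchors and the loose vertices are called \emph{protected}.

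In $\Gamma_\ell$, regard each pair of ports from one clique, and each loose vertex, as a path. Merge paths as long as two of them have adjacent ends. Fewer than $s$ paths remain, since $\alpha(\Gamma_\ell)<s$. The anchors join them into one cycle $C_\ell$, which contains all protected vertices of $D_\ell$ and the edge between the ports of each clique. (If $|D_\ell|\le2$, we use single vertices instead.) The edge between two ports can be replaced by a path through any subset of their clique.

Consider all edges of the cycles $C_\ell$ and of the cliques. By (i), we can assign distinct links to them. Each such edge $vw$ then becomes a path $vbw$ in $H$, with $b$ in the relevant set $V(\cJ_t)$. Let $\cE$ be the set of edges of $H$ arising in this way. It has maximum degree at most $M+1$.

If $e=vb\in\cE$ and $v\in\Lambda_j$, put $S_e=S_j$. The vertex $b$ lies in an earlier level than $v$. By \eqref{eq:level} and monotonicity, neither end of $e$ is in $\bl(S_e)$. Claim~\ref{cl:real} therefore assigns to the edges of $\cE$ internally disjoint paths whose interiors avoid all protected vertices and have a thin union. Only some of these paths will be selected.

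We process the levels from the last to the first. A vertex is \emph{used} if it lies in the interior of a selected path. Paths selected at level $j$ will have their interiors outside $S_j$. So when we reach a level, it is already settled which of its vertices are used.

Suppose first that $\Lambda_j$ is not a block. In each of its cliques, replace the edge of $C_\ell$ between the ports by a path through exactly the unused vertices of the clique. For every $v\in\Lambda_j$ now on $C_\ell$, select the paths of the two edges $vb\in\cE$ that correspond to its edges on $C_\ell$.

Now suppose that $\Lambda_j=V_t$ is a block. All sets $D_\ell$ linked through $\cJ_t$ lie in later levels. So we know the set $Z_t\subseteq V(\cJ_t)$ of middle vertices $b$ that their cycles take. Partition $H[F_t\sm Z_t]$ by Lemma~\ref{lem:flex}, and partition the unused vertices of $V_t\sm F_t$ by Theorem~\ref{thm:alpha}. As $\alpha(V_t)\le4a_t$, this takes $O(a_tr\log r)$ cycles of $H$. For the block from step 2, Theorem~\ref{thm:alpha} alone gives $O(r^2\log r)$ cycles.

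In both cases, apply Claim~\ref{cl:real} to the edges of these cycles with $S_e=S_j$, and select all the resulting paths. Here $P'$ consists of the protected vertices, the interiors of the paths for $\cE$, and the interiors of the paths found for the blocks already processed. This is a union of at most $4\alpha+7\le50r$ thin sets.

At the end, each vertex of $Q$ is either used or lies on exactly one of our cycles in $H$, and never both. The selected paths have disjoint interiors in $U\sm P$. They turn the cycles of $H$ into disjoint monochromatic cycles of $G$ that cover $Q$ and lie in $(Q\cup U)\sm P$. The number of cycles is $O(r^2\log r)+\sum_tO(a_tr\log r)=O(r^2\log r)$. \qed

\section{Lower bounds}\label{sec:lower}

Li and Wang \cite{LW} color each edge by means of an injection carried by one of its ends. We let both ends carry injections. This gives a bipartite coloring in which each of the two sides is hard to cover.

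Let $\mathcal A$ be the set of maps $\pi\colon[q]\to[4q]\times[q]$ whose first coordinate is injective. Let $\mathcal B$ be the set of pairs $(y,\tau)$, where $y\in[q]$ and $\tau=(\tau_x)_{x\in[4q]}$ is a family of injections $[q]\to[4q]$. Take sets $V$ and $V'$ of equal size. Give their vertices \emph{types} from $\mathcal A$ and $\mathcal B$, respectively, so that within each set all types occur equally often. The edge between types $\pi$ and $(y,\tau)$ receives the color
\[ (x,\tau_x(z))\in[4q]^2,\qquad\text{where }(x,z)=\pi(y). \]

\begin{claim}\label{cl:gadget}
Consider $t$ disjoint monochromatic cycles between $V$ and $V'$, none of them a single vertex. There is a set of at least an $e^{-t/q^2}$ fraction of the types in $\mathcal A$, such that the cycles cover at most $t|V|/q^3$ vertices of these types. The same holds for $\mathcal B$.
\end{claim}

\begin{proof}
The \emph{cell} $(y,x,z,w)$ consists of the vertices of $V$ with $\pi(y)=(x,z)$, together with the vertices of $V'$ of a type $(y,\tau)$ with $\tau_x(z)=w$. Every edge of color $(x,w)$ lies in such a cell. By injectivity, the cells with given $x$ and $w$ are disjoint. So each cycle lies in one cell of its own color, to which we assign it. It has equally many vertices on the two sides.

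Let $t_y$ be the number of cycles assigned to cells with first entry $y$, and call $y$ \emph{heavy} if $t_y>q^2$. There are at most $t/q^2$ heavy values. The cycles belonging to one value cover at most $|V'|/q$ vertices on each side. So those with heavy $y$ cover at most $t|V|/q^3$ vertices of $V$. Now reveal a uniformly random $\pi\in\mathcal A$ one value at a time. There are always at least $3q^2$ equally likely options. Hence $\pi$ avoids the cells of all other cycles with probability at least
\[ \prod_{y\text{ not heavy}}\Big(1-\frac{t_y}{3q^2}\Big)\ge e^{-t/q^2}. \]

For $\mathcal B$, call $(y,x,z)$ heavy if more than $q$ cycles are assigned to cells beginning with this triple. There are at most $t/q$ heavy triples, and the cells of one triple meet $V$ in $|V|/(4q^2)$ vertices. So their cycles cover at most $t|V|/q^3$ vertices of $V'$. Given $y$, each value $\tau_x(z)$ has at least $3q$ options when it is revealed. As before, a random $\tau$ avoids the cells of all other cycles with probability at least $e^{-t_y/q}$. By convexity, the average of this over $y$ is at least $e^{-t/q^2}$.
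\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:alpha}]
By taking $\alpha$ disjoint copies, it suffices to color a complete graph. We may also assume that $r$ is large. Put $L=\lfloor(\log q)/8\rfloor$ and $h=16q^2L$, where $q$ is the largest integer with $2h\le r$. Then $hL=\Omega(r\log r)$.

Take layers $V_1,\dots,V_L$ of equal size. Each vertex of $V_j$ has a \emph{class} in $\mathbb Z_h$. For each $j'\ne j$ it also has a type, from $\mathcal A$ if $j<j'$ and from $\mathcal B$ otherwise. All combinations occur equally often in $V_j$. An edge inside a layer is colored by the sum of the classes of its ends. The edges between $V_j$ and $V_{j'}$ are colored as above, using palette number $j+j'\bmod L$ out of $L$ further disjoint palettes of size $16q^2$. This uses at most $2h$ colors. A monochromatic cycle either lies in at most two classes of one layer, or runs between exactly two layers.

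Suppose that there is a partition into at most $hL/8$ cycles. Then some layer $V_j$ is met by at most $h/4=4q^2L$ of them. The cycles inside $V_j$ miss at least half of its classes. Apply Claim~\ref{cl:gadget} to $V_j$ and each other layer. Consider the vertices of $V_j$ that lie in a missed class and have all their types in the sets given by the claim. They form a fraction of at least $e^{-4L}/2\ge1/(2\sqrt q)$ of $V_j$. The cycles cover at most $4L|V_j|/q$ of them. For large $q$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We may assume $r\ge3$. Let $H$ be a fixed $(r-1)$-colored graph with $\alpha(H)\le r-1$ that needs $\Omega(r^2\log r)$ cycles. Identify $V(H)$ with a fixed set $X\subseteq[n]$. Since $np^{r+1}\to0$, w.h.p.\ $X$ is independent in $G$ and no vertex has more than $r$ neighbors in $X$. Sets of this kind are also the basis of the colorings in \cite{BD,BKS}.

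Give color $r$ to all edges that miss $X$. If $u\notin X$ has fewer than $r$ neighbors in $X$, give its edges to $X$ distinct colors from $[r-1]$. If it has exactly $r$, then two of these neighbors $v,w$ are adjacent in $H$. Give $uv$ and $uw$ the color of $vw$, and use each of the other $r-2$ colors in $[r-1]$ once on the remaining edges from $u$ to $X$.

A monochromatic cycle of $G$ that has at least two vertices in $X$ alternates between $X$ and its complement. Its consecutive vertices in $X$ are adjacent in $H$ in the same color. So every partition of $G$ induces a partition of $H$ with no more cycles.
\end{proof}

\section{Concluding remarks}

Theorems~\ref{thm:main} and~\ref{thm:lower} determine, up to constant factors, the threshold for partitions into boundedly many monochromatic cycles and the number of cycles needed near it. Some related questions remain open.
\begin{itemize}
\item Our lower bound uses that the cycles are disjoint. If they may overlap, as in \cite{KMNSS}, then the optimal number near the threshold lies between $\Omega(r^2)$, by \cite{BKS}, and $O(r^2\log r)$. We have not determined its order.
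\item For $p=1$ the number of cycles is $\Theta(r\log r)$. How does it fall from $\Theta(r^2\log r)$ as $p$ grows beyond $n^{-1/(r+1)}$?
\item The two bounds in Theorem~\ref{thm:alpha} match when $\alpha$ is at most polynomial in $r$. Do $O(\alpha r\log r)$ cycles suffice for all $\alpha$?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{BD} D.~Bal and L.~DeBiasio. Partitioning random graphs into monochromatic components. \emph{Electron. J. Combin.}, 24(1):P1.18, 2017.
\bibitem{BS} J.~A. Bondy and M.~Simonovits. Cycles of even length in graphs. \emph{J. Combin. Theory Ser. B}, 16:97--105, 1974.
\bibitem{BKS} M.~Buci\'c, D.~Kor\'andi, and B.~Sudakov. Covering graphs by monochromatic trees and Helly-type results for hypergraphs. \emph{Combinatorica}, 41:319--352, 2021.
\bibitem{CE} V.~Chv\'atal and P.~Erd\H os. A note on Hamiltonian circuits. \emph{Discrete Math.}, 2:111--113, 1972.
\bibitem{DP} F.~Di Braccio and V.~Patel. Monochromatic cycle partitions of $r$-edge-coloured graphs with high minimum degree. arXiv:2601.22117, 2026.
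\bibitem{EGP} P.~Erd\H os, A.~Gy\'arf\'as, and L.~Pyber. Vertex coverings by monochromatic cycles and trees. \emph{J. Combin. Theory Ser. B}, 51:90--95, 1991.
\bibitem{FS} J.~Fox and B.~Sudakov. Dependent random choice. \emph{Random Structures Algorithms}, 38:68--99, 2011.
\bibitem{GRSS} A.~Gy\'arf\'as, M.~Ruszink\'o, G.~N. S\'ark\"ozy, and E.~Szemer\'edi. An improved bound for the monochromatic cycle partition number. \emph{J. Combin. Theory Ser. B}, 96:855--873, 2006.
\bibitem{Hax95} P.~E. Haxell. A condition for matchability in hypergraphs. \emph{Graphs Combin.}, 11:245--248, 1995.
\bibitem{Hax97} P.~E. Haxell. Partitioning complete bipartite graphs by monochromatic cycles. \emph{J. Combin. Theory Ser. B}, 69:210--218, 1997.
\bibitem{KMNSS} D.~Kor\'andi, F.~Mousset, R.~Nenadov, N.~\v Skori\'c, and B.~Sudakov. Monochromatic cycle covers in random graphs. \emph{Random Structures Algorithms}, 53:667--691, 2018. arXiv:1712.03145.
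\bibitem{LL} R.~Lang and A.~Lo. Monochromatic cycle partitions in random graphs. \emph{Combin. Probab. Comput.}, 30:136--152, 2021.
\bibitem{LW} H.~Li and L.~Wang. Superlinear lower bounds for monochromatic path partitions. arXiv:2608.09895, 2026.
\bibitem{Pok} A.~Pokrovskiy. Partitioning edge-coloured complete graphs into monochromatic cycles and paths. \emph{J. Combin. Theory Ser. B}, 106:70--97, 2014.
\bibitem{Sar} G.~N. S\'ark\"ozy. Monochromatic cycle partitions of edge-colored graphs. \emph{J. Graph Theory}, 66:57--64, 2011.
\end{thebibliography}

\end{document}
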